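\documentclass{amsart}

\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
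\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Th}{Th}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\begin{document}

\title[Definable predicates on the hyperfinite $\mathrm{II}_1$ factor]{A classification of the definable predicates on the hyperfinite $\mathrm{II}_1$ factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all definable predicates on the hyperfinite $\mathrm{II}_1$ factor $\cR$. They are the unitarily invariant, uniformly continuous functions whose values on rational matrices can be described, to each fixed accuracy, in first-order arithmetic. The main tool is a single formula that defines, with parameters, every finite set of unitaries in $\cR$. It follows that the theory of $\cR$ is Turing equivalent to true arithmetic and that its quantifier hierarchy never collapses. We also show that no $\mathrm{II}_1$ factor has a computable theory, and that every separable factor elementarily equivalent to $\cR$, other than $\cR$ itself, contains $L(G)$ for each finitely presented hyperlinear group $G$. Finally, we give a formula for the Wasserstein distance between types and compute the definable closures of explicit quantum expanders and of Gaussian matrices in $\cR^{\cU}$.
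\end{abstract}

\maketitle

\section{Introduction}

The type of a tuple in a tracial von Neumann algebra records the values of all formulas built from traces of polynomials by continuous operations, suprema and infima \cite{BYBHU,FHS}. Jekel \cite{Jekel} developed optimal transport with types as the probability distributions and with \emph{definable predicates}, the uniform limits of formulas, as the test functions. He proved Monge--Kantorovich duality in this setting and showed that definable closures are generated by definable functions. This framework underlies recent work on free information geometry \cite{JekelInfo,JekelChron}.

The framework leaves a basic question open: \emph{which functions are definable predicates?} For a diffuse probability space they are the continuous functions of the law. For $\mathrm{II}_1$ factors, the known results say that various simple answers are wrong. No $\mathrm{II}_1$ factor has quantifier elimination \cite{Farah}. The hyperfinite factor $\cR$ is not model complete \cite{FGHS}, nor is any factor $\cM$ such that $M_2(\cM)$ embeds into $\cM^{\cU}$ \cite{FJP}. The universal theory of $\cR$ is not computable \cite{GHuniversal}, by $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY}. The theories of the matrix algebras do not converge \cite{AT,AG}. We know of no earlier description of the definable predicates of any $\mathrm{II}_1$ factor.

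Our main result gives such a description for $\cR$. Since a definable predicate relative to $\Th(\cR)$ is determined by its values on $\cR$, the description also covers the ultrapowers $\cR^{\cU}$. We use the following notation:
\begin{itemize}
\item $D_1$ is the operator norm unit ball, and $\norm{\bx}_2=(\sum_j\tr(x_j^*x_j))^{1/2}$ for a tuple $\bx$.
\item $\cR$ is the closure of $\bigcup_{k\geq2}M_{2^k}(\C)$, and $\cD$ is the set of contractions in this union with entries in $\Q[i]$.
\item A set $S\subseteq\cD^m$ is \emph{arithmetical} if its set of G\"odel numbers is first-order definable in $(\N,+,\times)$.
\item For nonempty $S\subseteq \cD^m$, we put $d_S(\bx)=\inf\{\norm{\bx-u\ba u^*}_2:\ba\in S,\ u\in U(\cR)\}$.
\end{itemize}

\begin{theorem}\label{thm: main}
A function $\phi:(D_1^{\cR})^m\to\R$ is a definable predicate if and only if the following hold.
\begin{enumerate}[(1)]
\item $\phi(u\bx u^*)=\phi(\bx)$ for all $\bx$ and all $u\in U(\cR)$.
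\item $\phi$ is uniformly continuous with respect to $\norm{\cdot}_2$.
\item For all rationals $p<q$, some arithmetical set $S\subseteq\cD^m$ contains every $\ba\in\cD^m$ with $\phi(\ba)\leq p$ and no $\ba$ with $\phi(\ba)\geq q$.
\end{enumerate}
Moreover, $d_S$ is a definable predicate for every nonempty arithmetical set $S\subseteq\cD^m$.
\end{theorem}

The three conditions are easily seen to be necessary. Condition (3) holds for any function obtained from the matrix entries by computable operations and finitely many limits, suprema and infima. Thus invariance and uniform continuity are the only restrictions on what such a description may do. For instance, it may involve moments of unbounded degree, or the prime factorization of the dimension of a representation. The theorem is a metric analog of bi-interpretability with arithmetic, familiar from the model theory of groups and rings \cite{Nies}.

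The proof rests on the fact that formulas can quantify over finite sets. Write $d_\infty(\bu,\bu')=\max_j\norm{u_j-u_j'}_2$.

\begin{theorem}\label{thm: finite sets}
For each $k$ there is a formula $\delta_k(\bu;\bz)$, in a $k$-tuple $\bu$ and a $(k+5)$-tuple $\bz$ of unitaries, with the following property. Let $\cM$ be a $\mathrm{II}_1$ factor, let $F$ be a nonempty finite set of $k$-tuples of unitaries from a matrix subfactor of $\cM$, and let $\eta>0$. Then there is $\bz\in U(\cM)^{k+5}$ such that
\[
|\delta_k^{\cM}(\bu;\bz)-d_\infty(\bu,F)|\leq\eta\quad\text{for all }\bu\in U(\cM)^k.
\]
\end{theorem}

The formula depends neither on $|F|$ nor on $\eta$. The closest earlier work uses quantum expanders to define subalgebras, as in Farah, Jekel and Pi \cite{FJP}, and in Alekseev and Thom \cite{AT}, who define internal subalgebras of matrix ultraproducts and recover certain finite group actions. We borrow that idea to define matrix subfactors. The new step is to store an arbitrary list of unitaries in boundedly many parameters, so that every entry can be read with the same Lipschitz constant. Counting finite sets then gives arithmetic. A stability argument for $U(n)$ connects the resulting integers back to matrices.

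We turn to consequences. Goldbring and Hart \cite{GHhyper} showed that $\Th(\cR)$ is hyperarithmetic. We find its exact degree.

\begin{theorem}\label{thm: degree}
The theory of $\cR$ is Turing equivalent to the theory of $(\N,+,\times)$. For every $k$, there is a formula in two variables that is not a uniform limit on $\cR$ of continuous combinations of formulas with at most $k$ blocks of quantifiers.
\end{theorem}

Uncomputability of the theory was known for Connes-embeddable factors \cite{GHuniversal} and for locally universal ones \cite{AM}, in both cases already at the universal level and by way of quantum complexity theory. For the full theory, we need no hypothesis and no complexity theory.

\begin{theorem}\label{thm: undecidable}
No $\mathrm{II}_1$ factor has a computable theory.
\end{theorem}

Next, $\cR$ is far from every other separable model of its theory. Call a non-commutative law $\mu$ \emph{arithmetical} if the relation $\re\mu(p)<q$, between $*$-polynomials $p$ over $\Q[i]$ and rationals $q$, is arithmetical.

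\begin{theorem}\label{thm: models}
Let $\cM$ be a separable $\mathrm{II}_1$ factor elementarily equivalent to $\cR$. Either $\cM\cong\cR$, or $\cM$ contains every Connes-embeddable tracial $\mathrm{W}^*$-algebra generated by a finite tuple with arithmetical law.
\end{theorem}

In the second case $\cM$ contains $L(G)$ for every finitely presented hyperlinear group $G$, including $\mathbb{F}_2$ and $\mathrm{SL}_3(\Z)$. In particular, $\cR$ is determined by its theory among separable factors with the Haagerup property.

Our last results concern the objects studied in \cite{Jekel}. The Wasserstein distance $d_W(\mu,\nu)$ of two types is the infimum of $\norm{\bx-\by}_2$ over realizations in a common model, and $\mu[\phi]$ is the value of a definable predicate $\phi$ on $\mu$.

\begin{proposition}\label{prop: Wasserstein}
For types $\mu,\nu$ of $m$-tuples of contractions relative to $\Th(\cR)$,
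\[
d_W(\mu,\nu)=\sup\{\nu[d_S]:\varnothing\neq S\subseteq\cD^m\text{ arithmetical},\ \mu[d_S]=0\}.
\]
\end{proposition}

In \S\ref{subsec: expanders} we fix a computable sequence of quantum expanders $\bv^{(k)}\in U(2^k)^2$. Gaussian matrices have spectral gap as well, yet the two definable closures are very different.

\begin{theorem}\label{thm: dcl}
Let $\cU$ be a free ultrafilter.
\begin{enumerate}[(1)]
\item For $\bv=[\bv^{(k)}]$, the unit ball of $\dcl^{\cR^{\cU}}(\bv)$ is the $\norm{\cdot}_2$-closure of the set of $[a_k]$, where $(a_k)$ is an arithmetical sequence with $a_k\in\cD\cap M_{2^k}(\C)$.
\item Let $\bx^{(k)}$ be an $m$-tuple of independent normalized GUE matrices of size $2^k$. Almost surely, $\bx=[\bx^{(k)}]$ satisfies $\dcl^{\cR^{\cU}}(\bx)=\mathrm{W}^*(\bx)$.
\end{enumerate}
\end{theorem}

We do not classify the definable predicates of matrix ultraproducts or of free group factors. Our coding needs a commutant much larger than the matrices being coded, and hyperfiniteness is used to keep the coded sets finite.

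The paper is organized as follows. In \S\ref{sec: preliminaries} we fix conventions. In \S\ref{sec: finite sets} we prove Theorem \ref{thm: finite sets}. In \S\ref{sec: arithmetic} we interpret arithmetic and prove Theorem \ref{thm: undecidable}. In \S\ref{sec: classification} we prove Theorem \ref{thm: main}, and in \S\ref{sec: applications} we deduce the remaining results.

\section{Preliminaries}\label{sec: preliminaries}

\subsection{Background on operator algebras}

The normalized trace of a finite factor is $\tr$, and $d(x,X)$ is the $\norm{\cdot}_2$-distance from $x$ to a set $X$. A \emph{matrix subfactor} is a unital subalgebra isomorphic to some $M_n(\C)$. We use the following standard facts.

\begin{fact}\label{fact: basic}
Let $\cB$ be a matrix subfactor of a $\mathrm{II}_1$ factor $\cM$, with conditional expectation $E_{\cB}$.
\begin{enumerate}[(1)]
\item $\cP=\cB'\cap\cM$ is a $\mathrm{II}_1$ factor and $\cM=\cB\otimes\cP$. For $s\in\cM$, the element $E_{\cB}(s)$ lies in the closed convex hull of $\{xsx^*:x\in U(\cP)\}$.
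\item For $s\in U(\cM)$, we have $d(s,U(\cB))\leq2d(s,\cB)$.
\item Two unital embeddings of $M_n(\C)$ into $\cM$ are unitarily conjugate. Two trace-preserving embeddings of a separable abelian $\mathrm{W}^*$-algebra are approximately unitarily conjugate in $\norm{\cdot}_2$.
\item Every contraction in $M_n(\C)$ is an average of two unitaries. Unitaries with entries in $\Q[i]$ are dense in $U(n)$.
\end{enumerate}
\end{fact}

\subsection{Formulas and definable predicates}

We follow \cite{FHS} and \cite[\S2]{Jekel}, and work on the unit ball, since other balls are obtained by scaling. A formula is \emph{restricted} if it is built from real parts of traces and $2$-norms of $*$-polynomials over $\Q[i]$, using rational affine combinations, $\max$, $\min$, and $\sup$ and $\inf$ over $D_1$. Restricted formulas are Lipschitz with computable constants, and they are uniformly dense in the definable predicates. We freely quantify over unitaries, because for $L$-Lipschitz $\phi$,
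\[
\inf_{u\in U(\cM)}\phi(u)=\inf_{x\in D_1}\bigl[\phi(x)+L\norm{1-x^*x}_2\bigr].
\]
The theory of $\cM$ is \emph{computable from} an oracle if the values in $\cM$ of restricted sentences can be computed from that oracle to any given accuracy.

Let $\varnothing^{(k)}$ denote the $k$th Turing jump. In $\cR$, every quantifier may be restricted to the dense set $\cD$, and each block of quantifiers then costs one jump. This gives the following; compare \cite{GHhyper}.

\begin{fact}\label{fact: upper bound}
If a restricted formula $\phi$ has at most $k$ blocks of quantifiers, then its values on $\cD^m$ are computable from $\varnothing^{(k)}$, uniformly in $\phi$ and $k$. In particular, $\{\ba\in\cD^m:\phi^{\cR}(\ba)<q\}$ is arithmetical for rational $q$, and $\Th(\cR)$ is computable from the theory of $(\N,+,\times)$.
\end{fact}

\begin{fact}[{\cite[\S9]{BYBHU}}]\label{fact: definable sets}
Suppose that a definable predicate is, in $\cR$, the distance to its zero set. Then the same holds in every model of $\Th(\cR)$, and suprema and infima of definable predicates over this zero set are definable predicates.
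\end{fact}

An element $y$ lies in $\dcl^{\cM}(\bx)$ if $y'\mapsto\norm{y'-y}_2$ is a definable predicate with parameters $\bx$.

\subsection{Expander pairs}\label{subsec: expanders}

We call $\bv=(v_1,v_2)\in U(n)^2$ an \emph{expander pair} if
\begin{equation}\label{eq: expander}
\norm{x-\tr(x)}_2^2\leq4\bigl(\norm{[x,v_1]}_2^2+\norm{[x,v_2]}_2^2\bigr)\quad\text{for all }x\in M_n(\C).
\end{equation}
For every $n$ there is a pair satisfying this with $2$ in place of $4$. It comes from the irreducible representations of $\mathrm{SU}(2)$ and the estimates of Lubotzky, Phillips and Sarnak \cite{LPS}; see \cite[\S3.1]{AT}. Hence there are expander pairs with entries in $\Q[i]$. Since \eqref{eq: expander} is decidable for such pairs, we may fix a computable sequence of them, $\bv^{(k)}\in U(2^k)^2$ for $k\geq2$.

Define the restricted formula
\[
\beta(s;\bv)=\sup_{x\in U}\Bigl(\norm{[s,x]}_2-4\norm{[x,v_1]}_2-4\norm{[x,v_2]}_2\Bigr).
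\]
It is nonnegative, $2$-Lipschitz in $s$, and $12$-Lipschitz in $\bv$.

\begin{lemma}\label{lem: beta}
Let $\cB$ be a matrix subfactor of a $\mathrm{II}_1$ factor $\cM$.
\begin{enumerate}[(1)]
\item For all $s\in D_1$ and $\bv\in U(\cM)^2$, we have $d(s,\cB)\leq\beta(s;\bv)+8d(v_1,\cB)+8d(v_2,\cB)$.
\item If $\bv$ is an expander pair in $\cB$ and $s\in D_1^{\cB}$, then $\beta(s;\bv)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\cP=\cB'\cap\cM$. For $x\in U(\cP)$ we have $\norm{[x,v_j]}_2\leq2d(v_j,\cB)$, so $\norm{s-xsx^*}_2$ is at most the right side of (1). Now apply Fact \ref{fact: basic}(1).

For (2), expand $x\in\cM=\cB\otimes\cP$ in an orthonormal basis of $L^2(\cP)$. Then \eqref{eq: expander} gives $d(x,\cP)\leq2\sum_j\norm{[x,v_j]}_2$, while $\norm{[s,x]}_2\leq2d(x,\cP)$.
\end{proof}

\section{Uniform definability of finite sets}\label{sec: finite sets}

The elements of a finite set will be indexed by a cyclic group $G$. We first define the regular representation of $G$, and then decode an arbitrary unitary from each group element.

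\subsection{Defining a cyclic group}

Let $(\xi_g)_{g\in G}$ be the standard basis of $\ell^2(G)$, with matrix units $e_{g,h}$, and let $\lambda_g\xi_h=\xi_{g+h}$. On $\ell^2(G)\otimes\ell^2(G)$, put $W(\xi_g\otimes\xi_h)=\xi_g\otimes\xi_{g+h}$. Then $W(\lambda_g\otimes1)W^*=\lambda_g\otimes\lambda_g$. The converse is the usual description of group-like elements. We need a quantitative form, in the spirit of the linearity test of \cite{BLR}.

\begin{lemma}\label{lem: group-like}
Every unitary $b$ on $\ell^2(G)$ satisfies
\[
\min_{g\in G}\norm{b-\lambda_g}_2\leq\norm{W(b\otimes1)W^*-b\otimes b}_2.
\]
\end{lemma}

\begin{proof}
We have $W(b\otimes1)W^*(\xi_g\otimes\xi_h)=\sum_{g'}b_{g',g}\,\xi_{g'}\otimes\xi_{h+g'-g}$. Therefore
\[
\tr\bigl((b\otimes b)^*W(b\otimes1)W^*\bigr)=\frac1{|G|^2}\sum_{g,g',h}|b_{g',g}|^2\,\overline{b_{h+g'-g,h}}=\frac1{|G|}\sum_{g,g'}|b_{g',g}|^2\,\overline{\tr(\lambda_{g'-g}^*b)}.
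\]
This is a convex combination, so its real part is at most $\max_g\re\tr(\lambda_g^*b)$. The claim follows from the identity $\norm{u-u'}_2^2=2-2\re\tr(u^*u')$ for unitaries.
\end{proof}

\subsection{Storing a list of unitaries}

Write $\bz=(v_1,v_2,W,\Sigma,y,f_1,\dots,f_k)$, now regarded as a tuple of unitary variables, and set
\begin{align*}
\Lambda(s;\bz)&=\beta(s;\bv)+\norm{WsW^*-s\Sigma s\Sigma^*}_2,\\
A_j(s;\bz)&=f_j\,(sys^*)\,f_j^*\,(sys^*)^*,\\
\delta_k(\bu;\bz)&=\inf_{s\in U}\Bigl[\max_{j\leq k}\norm{u_j-A_j(s;\bz)}_2+32\,\Lambda(s;\bz)\Bigr].
\end{align*}
Each $A_j$ is $4$-Lipschitz in $s$. The restricted formula $\delta_k$ is nonnegative and is $1$-Lipschitz in $\bu$ for $d_\infty$.

\begin{proof}[Proof of Theorem \ref{thm: finite sets}]
Write $F=\{\ba_g:g\in G\}$ with $G$ cyclic and $\ba_g=(a_{g,1},\dots,a_{g,k})\in U(n)^k$. Decompose $\cM=M_n(\C)\otimes\cB\otimes\cP$, where $\cB=B(\ell^2(G))$ and $\cP$ is a $\mathrm{II}_1$ factor.

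Let $\bv$ be an expander pair in $\cB$. Choose a second copy of $\cB$ inside $\cP$. On the tensor product of the two copies, let $W$ be as above and let $\Sigma$ be the flip. Then $\Lambda(\lambda_g;\bz)=0$ for all $g$. Conversely, let $s\in U(\cM)$. By Lemma \ref{lem: beta}(1) and Fact \ref{fact: basic}(2), some $b\in U(\cB)$ satisfies $\norm{s-b}_2\leq2\beta(s;\bv)$. The second term of $\Lambda$ is $3$-Lipschitz in $s$, so Lemma \ref{lem: group-like} gives
\begin{equation}\label{eq: near group}
\min_g\norm{s-\lambda_g}_2\leq4\norm{s-b}_2+\norm{WsW^*-s\Sigma s\Sigma^*}_2\leq8\Lambda(s;\bz).
\end{equation}

Next, give $\Omega=U(n)^G$ its Haar measure and embed $L^\infty(\Omega)$ into $\cP$, preserving the trace. Let $y_h\in M_n(\C)\otimes L^\infty(\Omega)$ be the coordinate function $\omega\mapsto\omega_h$. Fix $h\in G$ and $j\leq k$. Multiplying the coordinate $\omega_{h-g}$ on the left by $a_{g,j}$, for all $g$ at once, preserves the measure. By Fact \ref{fact: basic}(3), there is $f_{h,j}\in U(\cP)$ with
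\[
\norm{f_{h,j}\,y_{h-g}\,f_{h,j}^*-a_{g,j}\,y_{h-g}}_2\leq\eta\quad\text{for all }g\in G.
\]
Put $y=\sum_he_{h,h}y_h$ and $f_j=\sum_he_{h,h}f_{h,j}$. Since $\lambda_gy\lambda_g^*=\sum_he_{h,h}y_{h-g}$, we obtain
\begin{equation}\label{eq: decode}
\norm{A_j(\lambda_g;\bz)-a_{g,j}}_2\leq\eta\quad\text{for all }g\text{ and }j.
\end{equation}

Taking $s=\lambda_g$ shows that $\delta_k(\bu;\bz)\leq d_\infty(\bu,F)+\eta$. For arbitrary $s$, \eqref{eq: near group} and \eqref{eq: decode} put $(A_j(s;\bz))_j$ within $32\Lambda(s;\bz)+\eta$ of $F$. This gives $\delta_k(\bu;\bz)\geq d_\infty(\bu,F)-\eta$.
\end{proof}

We say that such a $\bz$ \emph{codes $F$ with accuracy $\eta$}. In $\cR$, any finite set is close to a matrix subfactor, so \emph{every} nonempty finite subset of $U(\cR)^k$ can be coded with any accuracy. We also need to control parameters that were not built as codes.

\begin{lemma}\label{lem: finite}
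For every $\bz\in U(\cR)^6$ and $t>0$, the set $\{u\in U(\cR):\delta_1(u;\bz)<t\}$ lies within distance $2t$ of a compact set.
\end{lemma}

\begin{proof}
Choose a matrix subfactor $\cB$ with $8d(v_1,\cB)+8d(v_2,\cB)\leq t/32$. If $\delta_1(u;\bz)<t$, then some unitary $s$ satisfies $\norm{u-A_1(s;\bz)}_2<t$ and $\beta(s;\bv)<t/32$. By Lemma \ref{lem: beta}(1), $s$ is within $t/8$ of $U(\cB)$. Hence $u$ is within $2t$ of the compact set $A_1(U(\cB);\bz)$.
\end{proof}

\section{Arithmetic in $\mathrm{II}_1$ factors}\label{sec: arithmetic}

\subsection{Statements with a margin}

A \emph{statement} is built from finitely many inequalities $\phi\leq c$ or $\phi\geq c$, where $\phi$ is a formula, using ``and'', ``or'', and quantifiers over unitaries. We write ``if $\phi<c$, then $Q$'' for ``$\phi\geq c$ or $Q$''. For $\gamma>0$, the statement $P^\gamma$ is obtained from $P$ by loosening every inequality by $\gamma$. Thus a hypothesis $\phi<c$ becomes $\phi<c-\gamma$.

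\begin{lemma}\label{lem: margin}
For each statement $P$ and $\gamma>0$, there is a $[0,1]$-valued formula $[P]_\gamma$ such that, in every $\mathrm{II}_1$ factor, $P$ implies $[P]_\gamma=1$, and $[P]_\gamma>0$ implies $P^\gamma$. If the formulas in $P$ are restricted and the constants and $\gamma$ are rational, then $[P]_\gamma$ is restricted and can be computed from these data.
\end{lemma}

\begin{proof}
Replace $\phi\leq c$ by $\phi-c$ and $\phi\geq c$ by $c-\phi$. Replace ``and'', ``or'', $\forall$, $\exists$ by $\max$, $\min$, $\sup$, $\inf$. By induction, the resulting formula $\Phi$ satisfies $P\Rightarrow\Phi\leq0$ and $\Phi<\gamma\Rightarrow P^\gamma$. Truncate $1-\Phi/\gamma$ to $[0,1]$.
\end{proof}

\subsection{Numerals}

Fix $\epsilon=10^{-3}$. Let $N(\bz)$ be the conjunction of the following statements.
\begin{enumerate}[(N1)]
\item There is $u$ with $\delta_1(u;\bz)\leq\epsilon$.
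\item For all $u,u'$, if $\delta_1(u;\bz)<5\epsilon$ and $\delta_1(u';\bz)<5\epsilon$, then $\norm{u-u'}_2\leq12\epsilon$ or $\norm{u-u'}_2\geq1$.
\item For all $u$, if $\delta_1(u;\bz)<5\epsilon$, then some $u'$ has $\delta_1(u';\bz)\leq\epsilon$ and $\norm{u-u'}_2\leq12\epsilon$.
\end{enumerate}
Suppose that $N^\epsilon(\bz)$ holds. Then the nonempty set $X(\bz)=\{u:\delta_1(u;\bz)<4\epsilon\}$ splits into \emph{clusters} of diameter at most $13\epsilon$, at mutual distance at least $1-\epsilon$. Each cluster contains a point with $\delta_1(u;\bz)\leq2\epsilon$, which we call a \emph{center}.

\begin{definition}
Put $\nu=[N]_\epsilon$. A \emph{numeral} is a tuple $\bz\in U(\cR)^6$ with $\nu(\bz)>0$. Its \emph{value} $|\bz|$ is the number of clusters in $X(\bz)$.
\end{definition}

By Lemma \ref{lem: finite}, $|\bz|$ is a positive integer. The unitaries $\lambda_g$, for $g\in\Z/n\Z$, have mutual distance $\sqrt2$. If $\bz$ codes them with accuracy $\epsilon$, then $N(\bz)$ holds. Hence every positive integer is the value of a numeral with $\nu(\bz)=1$.

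\begin{proposition}\label{prop: arithmetic}
From a first-order formula $\theta(n_1,\dots,n_r)$ about addition and multiplication of positive integers, one can compute a $[0,1]$-valued restricted formula $\theta^*$ with the following property. For numerals $\bz_1,\dots,\bz_r$ in $\cR$, the value $\theta^*(\bz_1,\dots,\bz_r)$ is $1$ if $\theta(|\bz_1|,\dots,|\bz_r|)$ holds, and is $0$ otherwise.
\end{proposition}

\begin{proof}
The relation $n_1n_2\leq n_3$ defines $1$, the order, and multiplication. It also defines addition, by J.~Robinson's observation \cite{Robinson} that positive integers satisfy $a+b=c$ if and only if $(ac+1)(bc+1)=c^2(ab+1)+1$. We translate negation by $1-\theta^*$, disjunction by $\max$, and $\exists n\,\theta$ by $\sup_{\bz}\min(\nu(\bz),\theta^*)$. So it remains to treat $n_1n_2\leq n_3$.

Let $I(\bz_1,\bz_2,\bz_3)$ state that there is $\bw\in U^8$ with the following two properties.
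\begin{enumerate}[({I}1)]
\item For all $u_1,u_2$ with $\delta_1(u_1;\bz_1)<4\epsilon$ and $\delta_1(u_2;\bz_2)<4\epsilon$, there is $u_3$ with $\delta_1(u_3;\bz_3)\leq2\epsilon$ and $\delta_3(u_1,u_2,u_3;\bw)\leq14\epsilon$.
\item For all triples $\bu,\bu'$ with $\delta_3(\bu;\bw)<17\epsilon$, $\delta_3(\bu';\bw)<17\epsilon$ and $\norm{u_3-u_3'}_2<1/4$, we have $d_\infty(\bu,\bu')\leq1/2$.
\end{enumerate}

Suppose that $|\bz_1||\bz_2|\leq|\bz_3|$. Choose one center in each cluster, and an injection from pairs of chosen centers for $\bz_1,\bz_2$ to chosen centers for $\bz_3$. Let $\bw$ code its graph with accuracy $\epsilon$. Then (I1) holds because clusters have diameter at most $13\epsilon$. In (I2), each of $\bu,\bu'$ is within $18\epsilon$ of a point of the graph. These two points coincide, since their third coordinates are less than $1-\epsilon$ apart. Thus $I$ holds.

Conversely, suppose that $I^\epsilon$ holds. For each pair of centers $u_1,u_2$, the loosened (I1) gives $u_3\in X(\bz_3)$ with $\delta_3(\bu;\bw)\leq15\epsilon$. If two of these $u_3$ lie in one cluster, the loosened (I2) shows that the corresponding $u_1$ lie in one cluster, and likewise the $u_2$. Hence $|\bz_1||\bz_2|\leq|\bz_3|$. Therefore $[I]_\epsilon$ is the required formula.
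\end{proof}

The formula $(n_1=n_2)^*$ is Lipschitz and equals $1$ on a repeated numeral. Hence there is a constant $\epsilon_1>0$ such that
\begin{equation}\label{eq: locally constant}
\text{numerals with }d_\infty(\bz,\bz')\leq\epsilon_1\text{ have the same value.}
\end{equation}

\subsection{Undecidability}

We use Trakhtenbrot's theorem \cite{Trakhtenbrot}, \cite[\S2.1]{BGG}: no computable set of first-order relational sentences contains all those with a finite model and none of those with no model.

\begin{proof}[Proof of Theorem \ref{thm: undecidable}]
Let $\theta$ be a first-order sentence with relation symbols $E_i$ of arities $k_i\geq1$. Let $T(\bz,(\bw_i)_i)$ be the conjunction of $N(\bz)$ and the following statement for each $i$: if $\delta_1(u_j;\bz)<5\epsilon$ for all $j\leq k_i$, then $\delta_{k_i}(\bu;\bw_i)\leq7\epsilon$ or $\delta_{k_i}(\bu;\bw_i)\geq1$.

Suppose that $T^\epsilon$ holds in a $\mathrm{II}_1$ factor $\cM$. The clusters of $X(\bz)$ form a structure, possibly infinite, in which $E_i$ means $\delta_{k_i}(\bu;\bw_i)\leq8\epsilon$. This does not depend on representatives, since $\delta_{k_i}$ is $1$-Lipschitz and the alternative is $\delta_{k_i}\geq1-\epsilon$.

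Take rational piecewise linear functions $\chi,\chi':[0,\infty)\to[0,1]$. Let $\chi$ be $1$ on $[0,1/4]$ and $0$ on $[1/2,\infty)$, and let $\chi'$ be $1$ on $[0,2\epsilon]$ and $0$ on $[4\epsilon,\infty)$. Translate $E_i(\bu)$ by $\chi(\delta_{k_i}(\bu;\bw_i))$ and equality by $\chi(\norm{u-u'}_2)$. Translate the connectives as before, and $\exists u$ by $\sup_u\min(\chi'(\delta_1(u;\bz)),\,\cdot\,)$. By induction, the translation $\theta^\flat$ equals the truth value of $\theta$ in the cluster structure. Put
\[
\sigma_\theta=\sup_{\bz,(\bw_i)}\min([T]_\epsilon,\theta^\flat).
\]

If $\theta$ has no model, then $\sigma_\theta^{\cM}=0$. If it has a model of size $n$, identify the domain with $\{\lambda_g:g\in\Z/n\Z\}$ in a matrix subfactor of $\cM$. Code the domain and the relations with accuracy $\epsilon$, after adding $(-1,\dots,-1)$ to each relation to make it nonempty. The added tuple has $d_\infty$-distance at least $\sqrt2$ from every tuple in the domain. Then $T$ holds and $\sigma_\theta^{\cM}=1$. Computing $\sigma_\theta^{\cM}$ to within $1/3$ would contradict Trakhtenbrot's theorem.
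\end{proof}

\section{Classification of the definable predicates}\label{sec: classification}

A formula can test an identity only to a fixed accuracy, so it cannot verify a long word by successive multiplication. To identify a matrix tuple, we instead test the whole multiplication table of a net in $U(n)$.

\subsection{Approximate representations of the unitary group}

The first step of the next proof is the averaging argument of Gowers and Hatami \cite{GowersHatami}, in the tracial form of \cite{DOT}. A related stability theorem for approximate $*$-isomorphisms of $\cR$ appears in \cite{ATUlam}. Below, $C$ denotes absolute constants.

\begin{lemma}\label{lem: stability}
Let $n\geq4$ and $0<\gamma<1$. Let $f:U(n)\to U(\cR)$ be a Borel map with finitely many values such that
\[
\norm{f(ab)-f(a)f(b)}_2\leq\gamma,\qquad|\tr(f(a))-\tr(a)|\leq\gamma\quad\text{for all }a,b.
\]
Then there is a unital $*$-homomorphism $\iota:M_n(\C)\to\cR$ with $\norm{f(a)-\iota(a)}_2\leq C\sqrt\gamma$ for all $a\in U(n)$.
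\end{lemma}

\begin{proof}
Let $\mathcal{N}=B(L^2(U(n)))\mathbin{\overline{\otimes}}\cR$, with its usual trace $\Tr$ and the associated $2$-norm. Let $\lambda$ be the left regular representation of $U(n)$. Define an isometry of right $\cR$-modules
\[
V:L^2(\cR)\to L^2(U(n))\otimes L^2(\cR),\qquad(V\xi)(b)=f(b^{-1})\xi.
\]
Then $\norm{\lambda(a)V-Vf(a)}_2\leq\gamma$. The projection $p=VV^*\in\mathcal{N}$ has trace $1$, and it is within $2\gamma$ of $h=\int\lambda(a)p\lambda(a)^*\,da$. The projection $q=1_{[1/2,1]}(h)$ is a nearest projection to $h$, so $\norm{q-p}_2\leq4\gamma$. It commutes with $\lambda$. From $q-p=q(q-p)+(q-p)p$ we get $\norm{q-p}_1\leq C\gamma$, and therefore
\begin{equation}\label{eq: character}
|\Tr(q\lambda(a))-\tr(a)|\leq C\gamma\quad\text{for all }a\in U(n).
\end{equation}

We show that most of $q$ carries the standard representation. For $\alpha\in\Z^n$, let $w(\alpha)$ be the trace of the part of $q$ on which the diagonal torus has weight $\alpha$. Let $w_0$ be the sum of $w$ over the standard basis vectors $e_1,\dots,e_n$. Take independent angles $t,t_1,\dots,t_n$, with $t$ uniform and $\mathbb{E}e^{ilt_j}=2^{-|l|}$ for $l\in\Z$. Apply \eqref{eq: character} to $a=\diag(e^{i(t+t_j)})$, multiply by $e^{-it}$, and take expectations. This gives
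\[
\frac12-C\gamma\leq\sum_{\alpha_1+\dots+\alpha_n=1}2^{-\norm{\alpha}_1}w(\alpha)\leq\frac{w_0}2+\frac{\Tr(q)-w_0}8,
\]
because every weight in the sum other than the $e_j$ has $\norm{\alpha}_1\geq3$. Hence $\Tr(q)-w_0\leq C\gamma$.

In any other irreducible representation, the weights $e_1,\dots,e_n$ account for at most half of the dimension. Indeed, let $r$ be their common multiplicity. There is no highest weight vector of weight $e_1$. So the simple raising operators embed the $e_1$ weight space into the sum of the spaces of weights $e_1+e_j-e_{j+1}$, for $1\leq j<n$. One of these has multiplicity at least $r/(n-1)$. Since $n\geq4$, its orbit under permutations has at least $n(n-1)$ elements, and so contributes at least $nr$ to the dimension.

Consequently, the standard isotypic part $q_0$ of $q$ satisfies $\Tr(q-q_0)\leq C\gamma$. In the standard isotypic corner of $\mathcal{N}$, which has trace $n^2$, the commutant of $\lambda$ is a $\mathrm{II}_1$ factor. We can therefore shrink or enlarge $q_0$ to a projection $q_1$ in that commutant with $\Tr(q_1)=1$ and $\norm{q_1-p}_2\leq C\sqrt\gamma$. Complete the polar part of $q_1p$ to a partial isometry $U$ from $p$ to $q_1$; then $\norm{U-p}_2\leq C\sqrt\gamma$. The map $a\mapsto V^*U^*\lambda(a)UV$ extends to a unital $*$-homomorphism $M_n(\C)\to\cR$, and it is within $C\sqrt\gamma$ of $f$.
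\end{proof}

\subsection{Arithmetical sets are definable}

We fix G\"odel numberings of matrices over $\Q[i]$ and of tuples of them. A \emph{numeral for} such an object is a numeral whose value is its G\"odel number. Inside a statement, with $\theta$ an arithmetical condition, we use the abbreviations
\begin{align*}
\text{``some numeral satisfying $\theta$ has $Q$''}&:\quad\exists\bz\,(\nu(\bz)\geq1\text{ and }\theta^*\geq1\text{ and }Q),\\
\text{``every numeral satisfying $\theta$ has $Q$''}&:\quad\forall\bz\,(\nu(\bz)\leq0\text{ or }\theta^*\leq0\text{ or }Q).
\end{align*}
After loosening by $\gamma<1/2$, the first produces a numeral with $\nu>1/2$ that satisfies $\theta$. The second still applies to all such numerals.

\begin{proposition}\label{prop: distance}
If $S\subseteq\cD^m$ is nonempty and arithmetical, then $d_S$ is a definable predicate on $\cR$.
\end{proposition}

\begin{proof}
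First suppose that $S$ consists of tuples of unitaries, and consider unitary $\bx$. Fix a rational $\gamma$ with $0<\gamma<\min(\epsilon_1/7,1/100)$. To each $\ba\in S$, with entries in $M_n(\C)$, attach a finite set $X_{\ba}\subseteq U(n)$ of matrices over $\Q[i]$ that is $\gamma$-dense for $\norm{\cdot}_2$ and contains $1,a_1,\dots,a_m$. Choosing the first such set makes the assignment arithmetical. Also fix a finite $\gamma$-dense set $Z$ of points of $\Q[i]$ in the closed unit disc.

Let $P(\bx)$ state that there are a numeral for some $\ba\in S$ and a parameter $\bw\in U^{12}$ with the following properties.
\begin{enumerate}[(P1)]
\item For every numeral for an element $b\in X_{\ba}$, there are a numeral $\bz$ for $b$ and a unitary $u$ with $\delta_7(\bz,u;\bw)\leq\gamma$.
\item For each $j\leq m$, there is a numeral $\bz$ for $a_j$ with $\delta_7(\bz,x_j;\bw)\leq\gamma$.
\item For each $\zeta\in Z$, the following holds. Let $\bz_1,\bz_2,\bz_3$ be numerals for $b_1,b_2,b_3\in X_{\ba}$ with $|\tr(b_1b_2b_3^*)-\zeta|\leq\gamma$, and let $u_1,u_2,u_3$ be unitaries with $\delta_7(\bz_i,u_i;\bw)<4\gamma$ for all $i$. Then $|\tr(u_1u_2u_3^*)-\zeta|\leq16\gamma$.
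\end{enumerate}

Suppose that $\bx=\iota(\ba)$, where $\ba\in S$ and $\iota:M_n(\C)\to\cR$ is a unital embedding. For each $b\in X_{\ba}$, choose a numeral $\bz_b$ for $b$ with $\nu(\bz_b)=1$. Let $\bw$ code $\{(\bz_b,\iota(b)):b\in X_{\ba}\}$ with accuracy $\gamma$. Then (P1) and (P2) hold. In (P3), the tuple $(\bz_i,u_i)$ is within $5\gamma$ of some $(\bz_b,\iota(b))$, and $b=b_i$ by \eqref{eq: locally constant}. Hence $|\tr(u_1u_2u_3^*)-\tr(b_1b_2b_3^*)|\leq15\gamma$, which proves (P3). Thus $P(\bx)$ holds.

Conversely, suppose that $P^\gamma(\bx)$ holds. For each $b\in X_{\ba}$, choose a unitary $f(b)$ as in the loosened (P1). The loosened (P3) applies to these unitaries and to the $x_j$, since for them $\delta_7\leq2\gamma<3\gamma$. In particular,
\[
|\tr(f(b_1)f(b_2)f(b_3)^*)-\tr(b_1b_2b_3^*)|\leq18\gamma\quad\text{for all }b_1,b_2,b_3\in X_{\ba}.
\]
The triple $(b,1,1)$ gives $|\tr(f(b))-\tr(b)|\leq18\gamma$, so $\norm{f(1)-1}_2\leq6\sqrt\gamma$. If $\norm{b_1b_2-b_3}_2\leq3\gamma$, we get $\norm{f(b_1)f(b_2)-f(b_3)}_2\leq C\sqrt\gamma$. Using the unitaries $x_j,f(1),f(a_j)$ gives $\norm{x_j-f(a_j)}_2\leq C\sqrt\gamma$. Extend $f$ to $U(n)$ by a Borel nearest point map. For small $\gamma$, Lemma \ref{lem: stability} and Fact \ref{fact: basic}(3) yield
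\[
d_S(\bx)\leq\eta:=C\sqrt m\,\gamma^{1/4}.
\]

We have shown that $[P]_\gamma$ equals $1$ on all unitary conjugates of elements of $S$, and vanishes wherever $d_S>\eta$. Since $d_S\leq2\sqrt m$,
\[
d_S(\bx)-\eta\leq\inf_{\by\in U^m}\Bigl[\norm{\bx-\by}_2+2\sqrt m\,\bigl(1-[P]_\gamma(\by)\bigr)\Bigr]\leq d_S(\bx).
\]
Letting $\gamma\to0$ shows that $d_S$ is a uniform limit of formulas on $U(\cR)^m$.

For general $S$, fix a rational $\eta>0$. Let $S'$ be the set of pairs $(\bu,\bu')$ of unitary tuples in $\cD^m$ such that $(\bu+\bu')/2$ is within $\eta$ of an element of $S$. This set is arithmetical. By Fact \ref{fact: basic}(4),
\[
\inf_{\bu,\bu'\in U^m}\Bigl[\norm{\bx-(\bu+\bu')/2}_2+d_{S'}(\bu,\bu')\Bigr]
\]
is within $\eta$ of $d_S(\bx)$ for all $\bx\in D_1^m$. It is a definable predicate by the first part.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
A definable predicate $\phi$ satisfies (1) and (2). Given $p<q$, choose a restricted formula $\psi$ within $(q-p)/3$ of $\phi$. By Fact \ref{fact: upper bound}, the set $\{\ba:\psi(\ba)<(p+q)/2\}$ verifies (3).

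Conversely, assume (1)--(3). By (2), $\phi$ is bounded, and we may assume that $\phi\geq0$. Fix a rational $h>0$ and an integer $K\geq\sup\phi/h$. Choose $c>0$ such that $\norm{\bx-\by}_2\leq c$ implies $|\phi(\bx)-\phi(\by)|\leq h$. For $0\leq i\leq K$, let $S_i$ be given by (3) for $p=ih$ and $q=(i+1)h$. Put $\chi_i=\min(1,d_{S_i}/c)$, or $\chi_i=1$ if $S_i$ is empty. Each $\chi_i$ is definable by Proposition \ref{prop: distance}.

If $\phi(\bx)<ih$, then $\chi_i(\bx)=0$ by density of $\cD$. If $\phi(\bx)\geq(i+2)h$, then $\chi_i(\bx)=1$ by (1) and the choice of $c$. Hence $h\sum_i\chi_i$ is within $2h$ of $\phi$. Since $h$ was arbitrary, $\phi$ is definable.
\end{proof}

\section{Types, models, and definable closures}\label{sec: applications}

\subsection{The quantifier hierarchy}

We first record that the expander pairs $\bv^{(k)}$ can be told apart uniformly.

\begin{lemma}\label{lem: separation}
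Let $u\in U(\cR)$.
\begin{enumerate}[(1)]
\item If $k\neq l$, then $\norm{\bv^{(k)}-u\bv^{(l)}u^*}_2\geq1/20$.
\item For a contraction $a\in M_{2^k}(\C)$, we have $\norm{a-uau^*}_2\leq6\norm{\bv^{(k)}-u\bv^{(k)}u^*}_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $l>k$. The algebra $uM_{2^l}(\C)u^*$ contains $4^l$ orthonormal unitaries, while $M_{2^k}(\C)$ has dimension $4^k$. So one of these unitaries, say $s$, has $d(s,M_{2^k}(\C))^2\geq3/4$. By Lemma \ref{lem: beta}, $\beta(s;\bv^{(k)})\geq\sqrt3/2$ and $\beta(s;u\bv^{(l)}u^*)=0$. Since $\beta$ is $12$-Lipschitz in $\bv$, (1) follows. For (2), take $x=u$ in the supremum defining $\beta(a;\bv^{(k)})=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: degree}]
Proposition \ref{prop: arithmetic}, applied to sentences, reduces the theory of $(\N,+,\times)$ to $\Th(\cR)$. Fact \ref{fact: upper bound} gives the reverse reduction.

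Given $k$, choose an arithmetical set $\Theta\subseteq\{2,3,\dots\}$ that is not computable from $\varnothing^{(k)}$, and let $S=\{\bv^{(l)}:l\in\Theta\}$. By Lemma \ref{lem: separation}, $d_S(\bv^{(l)})$ is $0$ for $l\in\Theta$ and is at least $1/20$ otherwise. Let $\psi$ be a formula within $1/200$ of $d_S$. If $\psi$ could be approximated as in the statement, then it could be approximated by restricted formulas with at most $k$ blocks and their restricted combinations. Fact \ref{fact: upper bound} would then compute $\Theta$ from $\varnothing^{(k)}$.
\end{proof}

\subsection{The Wasserstein distance}

\begin{proof}[Proof of Proposition \ref{prop: Wasserstein}]
Each $d_S$ is $1$-Lipschitz in every model of $\Th(\cR)$, which gives the inequality $\geq$.

Let $t<d_W(\mu,\nu)$. By compactness, there are restricted formulas $\phi,\psi$ with $\mu[\phi]<0$ and $\nu[\psi]<0$ such that $\phi(\bx)<0$ and $\psi(\by)<0$ imply $\norm{\bx-\by}_2\geq t$ in every model. Let $S=\{\ba\in\cD^m:\phi(\ba)<0\}$, which is nonempty and arithmetical. In $\cR$ we have $\min(-\phi,d_S)\leq0$ and $\min(-\psi,t-d_S)\leq0$ everywhere. These inequalities hold in every model, so $\mu[d_S]=0$ and $\nu[d_S]\geq t$.
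\end{proof}

\subsection{Models of the theory of $\cR$}

\begin{proof}[Proof of Theorem \ref{thm: models}]
Let $Y=\{\bv^{(k)}:k\geq2\}$, and write $d_k=d_{\{\bv^{(k)}\}}$. Let $Y^{\cM}$ be the zero set of $d_Y$ in $\cM$. We use Fact \ref{fact: definable sets} to transfer inequalities about zero sets from $\cR$ to $\cM$. By Lemma \ref{lem: separation}, on $Y^{\cM}$ each $d_k$ is either $0$ or at least $1/20$.

Suppose first that every $\bv\in Y^{\cM}$ has $d_k(\bv)=0$ for some $k$. Then $\bv$ has the law of $\bv^{(k)}$, and so it generates a matrix subfactor. For each $m$, hyperfiniteness and Lemma \ref{lem: beta}(2) show that $\cR$ satisfies
\[
\sup_{\bx\in D_1^m}\ \inf_{d_Y(\bv)=0}\ \max_j\beta(x_j;\bv)=0.
\]
Hence so does $\cM$. By Lemma \ref{lem: beta}(1), every finite subset of $\cM$ is arbitrarily close to a matrix subfactor. Thus $\cM\cong\cR$ by the theorem of Murray and von Neumann.

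Otherwise, some $\bv\in Y^{\cM}$ has $d_k(\bv)\geq1/20$ for all $k$. Let $\mu$ be a Connes-embeddable arithmetical law. After scaling, it is a law of $m$ contractions. Fix a computable metric for the convergence of moments. Let $\ba_k$ be the first tuple in $(\cD\cap M_{2^k}(\C))^m$ whose law minimizes the distance to $\mu$ up to an error $1/k$. The sequence $(\ba_k)$ is arithmetical, and its laws converge to $\mu$.

Put $S=\{(\bv^{(k)},\ba_k):k\geq2\}$. By transfer, $\inf_{\by}d_S(\bv,\by)=0$. So $d_S$ has a zero $(\bv',\by)$ in $\cM$ with $\norm{\bv-\bv'}_2<1/40$, and then $d_k(\bv')>0$ for all $k$. Given a $*$-polynomial $p$ and $\eta>0$, choose $K$ such that $|\tr(p(\ba_k))-\mu(p)|\leq\eta$ for $k>K$. The inequality
\[
\min\bigl(d_2(\bv'),\dots,d_K(\bv'),\ |\tr(p(\by))-\mu(p)|-\eta\bigr)\leq0
\]
holds on the zero set of $d_S$ in $\cR$, and hence in $\cM$. It follows that $\by$ has law $\mu$.
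\end{proof}

\subsection{Definable closures}

\begin{proof}[Proof of Theorem \ref{thm: dcl}(1)]
Let $(a_k)$ be arithmetical, and put $a=[a_k]$ and $S=\{(\bv^{(k)},a_k):k\geq2\}$. If $d_S(\bv^{(k)},y)<1/20$, then Lemma \ref{lem: separation} gives $\norm{y-a_k}_2\leq7d_S(\bv^{(k)},y)$. Hence $\norm{y-a}_2\leq40\,d_S(\bv,y)$ for all contractions $y\in\cR^{\cU}$, and $d_S(\bv,a)=0$. Therefore
\[
\norm{y-a}_2=\inf_{y'\in D_1}\bigl[\norm{y-y'}_2+40\,d_S(\bv,y')\bigr],
\]
and $a\in\dcl(\bv)$. Definable closures are closed, so one inclusion follows.

Conversely, let $y\in\dcl(\bv)$ be a contraction. It is fixed by conjugation by every unitary that commutes with $\bv$. Thus Fact \ref{fact: basic}(1) gives $y=[y_k]$ with contractions $y_k\in M_{2^k}(\C)$. Given a rational $\eta>0$, choose a restricted formula $\psi$ with $|\psi(\bv,y')-\norm{y'-y}_2|\leq\eta$ for all contractions $y'$. Let $a_k$ be the first element of $\cD\cap M_{2^k}(\C)$ that minimizes $\psi(\bv^{(k)},\cdot)$ on this set up to an error $\eta$. This sequence is arithmetical by Fact \ref{fact: upper bound}. Finally, $\psi(\bv,[a_k])\leq\psi(\bv,y)+\eta\leq2\eta$, so $\norm{[a_k]-y}_2\leq3\eta$.
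\end{proof}

For the second part we use \cite[Theorem 1.4]{Jekel}: each element of $\dcl(\bx)$ is $f(\bx)$ for a definable function $f$. The function constructed there maps operator norm balls into operator norm balls. It is therefore uniformly $\norm{\cdot}_2$-continuous on balls, and it commutes with automorphisms and with ultrapowers.

\begin{proof}[Proof of Theorem \ref{thm: dcl}(2)]
Almost surely, $\norm{x_j^{(k)}}\leq3$ for large $k$. For each bound on the range, the definable functions on the ball of radius $3$ form a separable space under uniform convergence. So it suffices to prove that $f(\bx)\in\mathrm{W}^*(\bx)$ almost surely for a fixed $f$.

Let $n=2^k$. For a self-adjoint tuple $\mathbf{g}$ in $M_n(\C)$, let $\hat{\mathbf{g}}$ be its spectral truncation to $[-3,3]$, and put $F(\mathbf{g})=f(\hat{\mathbf{g}})$. By equivariance, $F(\mathbf{g})$ commutes with $M_n(\C)'\cap\cR$, so it lies in $M_n(\C)$. The map $F$ is $U(n)$-equivariant, and it is bounded and uniformly continuous independently of $n$.

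Let $F=\sum_dF_d$ be the Hermite expansion for the GUE measure. For independent GUE tuples $\mathbf{g},\mathbf{g}'$,
\[
2\sum_d(1-e^{-td})\,\mathbb{E}\norm{F_d(\mathbf{g})}_2^2=\mathbb{E}\norm[\big]{F(\mathbf{g})-F\bigl(e^{-t}\mathbf{g}+\sqrt{1-e^{-2t}}\,\mathbf{g}'\bigr)}_2^2.
\]
The right side tends to $0$ as $t\to0$, uniformly in $n$. Given $\eta>0$, there is thus a degree $D$, independent of $n$, with $\mathbb{E}\norm{F-\sum_{d\leq D}F_d}_2^2\leq\eta^2/10$.

The sum $\sum_{d\leq D}F_d$ is an equivariant polynomial map of degree at most $D$. By Procesi's theorem \cite{Procesi}, its value at $\mathbf{g}$ lies in the linear span of the words of length at most $D$ in $\mathbf{g}$. The Gram matrix of these words converges in probability to that of the words in a free semicircular family, which is invertible. Hence there is a constant $K$ with the following property. Let $\Phi(\mathbf{g})$ be the distance from $F(\mathbf{g})$ to the polynomials in $\hat{\mathbf{g}}$ of degree at most $D$ with coefficients bounded by $K$. Then $\Phi\leq\eta$ with probability greater than $1/2$ for large $n$.

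The function $\Phi$ is uniformly continuous independently of $n$. Gaussian concentration therefore gives $\mathbb{P}(\Phi>2\eta)\leq e^{-cn^2}$ for some $c>0$ and all large $n$. By the Borel--Cantelli lemma, $f(\bx)$ is almost surely within $2\eta$ of a polynomial in $\bx$. Letting $\eta\to0$ gives $\dcl(\bx)\subseteq\mathrm{W}^*(\bx)$, and the reverse inclusion always holds.
\end{proof}

\end{document}
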